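\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\hB}{\widehat B}
\newcommand{\tW}{\widetilde W}
\newcommand{\tK}{\widetilde K}

\begin{document}
\title{Feynman diagrams and gradient flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
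We prove that the renormalization group flow of the general quartic scalar theory in dimension $4-\ep$ is a gradient flow to all orders of perturbation theory. Up to the Jack-Osborn rotation of the fields, the Connes-Kreimer $\beta$-function is the gradient of a potential for a symmetric, positive definite formal metric. This answers a question raised by Wallace and Zia in 1974. The potential is the beta character of the vacuum graphs on the sphere.
\end{abstract}
\maketitle

\section{Introduction}

Connes and Kreimer \cite{ck1,ck2} identified minimal subtraction with a Birkhoff factorization, and read off the $\beta$-function from the residue of its negative part. B\u adi\c toiu and Rosenberg \cite{br} built a Lax pair flow from this factorization, and found that it differs from the Renormalization Group Flow (RGF). This leaves open what kind of dynamical system the RGF is. Consider $N$ scalar fields in dimension $D=4-\ep$ with the general interaction $\frac1{4!}g_{ijkl}\phi_i\phi_j\phi_k\phi_l$. In 1974, Wallace and Zia \cite{wz1,wz2} asked whether the flow of the tensor $g$ is a gradient flow for some Riemannian metric, and they verified this through three loops. We prove it to all orders. There are formal power series $A$ and $G_{IK}=G_{KI}$ in $(\ep,g)$, with $G$ positive definite at the origin, such that
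\begin{equation}\label{main}
\frac{\partial A}{\partial g^I}=\sum_K G_{IK}\,\bigl(-\ep g+B(g)\bigr)^K
\end{equation}
(Theorem~\ref{t:main}). Here $B$ is the minimally subtracted $\beta$-function corrected by the infinitesimal rotation of the fields found by Jack and Osborn \cite{jo}, so $\beta$ and $B$ define the same flow modulo $O(N)$. The series $A$ and $G$ are sums over graphs with coefficients independent of $N$. Thus \eqref{main} is a system of relations among the counterterms of Feynman diagrams at every loop order.

The closest earlier result is that of Jack and Osborn \cite{jo,os}. From the Weyl consistency conditions they derived, to all orders, an equation $\partial_IA=\sum T_{IK}B^K$ in which $T$ has an antisymmetric part. The two dimensional formula of Friedan and Konechny \cite{fk2} has such a term as well. These equations give a Lyapunov function, but not a gradient flow. Whether the antisymmetric part can be removed has been studied order by order, by Jack and Poole \cite{jp} through five loops and by Pannell and Stergiou \cite{ps1} through six. At six loops $\beta$ itself is not a gradient \cite{ps1}, so the rotation cannot be omitted. We know of no previous proof of \eqref{main} to all orders, even for $\ep=0$.

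In \S\S2-3, we set up dimensional regularization and minimal subtraction for couplings which depend on position. This material is classical in substance \cite{bm,col}. We include proofs, using ideas of Polchinski \cite{pol} and Costello \cite{cos}, because we must pass from flat space to the sphere while $D$ is complex.

In \S4, we construct the potential. The beta character of \cite[\S6]{br} is $\ep\,\varphi^{-1}\star(\varphi\circ Y)$, where $Y$ is the grading by loop number, and it has no pole at $\ep=0$. We show that its analogue for vacuum graphs on the sphere has no pole either. The sphere was proposed as a source of monotone quantities by Cardy \cite{cardy}, and in continuous dimension by Giombi and Klebanov \cite{gk}. Their free energy was matched with the potential at low orders in \cite{ps2}.

In \S5, we differentiate the conformal Ward identity in the direction of a first spherical harmonic. This expresses the gradient of the potential through a Hessian, which is automatically symmetric. The idea comes from the gradient formula for one dimensional boundaries and defects \cite{fk1,ckr}. In our case it produces the wrong vector field, on a space which also contains the masses. In \S6, we remove the masses with a formal invariant manifold and correct the vector field by an algebraic argument. As a consequence, the correction to scaling exponents of every real fixed point are real to all orders in $\ep$ (Corollary~\ref{c:real}). In \S7, we check the theorem against two known results.

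All statements concern formal power series in the couplings. We make no claim about convergence, and we do not treat fermions or gauge fields.

\section{The Feynman amplitudes in dimension $D$}

In this section we define amplitudes on flat space and on the sphere, and record their symmetries.

We use Wilson's integral in complex dimension; see \cite[Ch.~4]{col}, \cite{et}. Let $\E$ be an infinite dimensional real Euclidean space. By a function on $\E^n$ we mean a smooth function of the scalar products $x_i\cdot x_j$ and of the projections $x_i'$ of the $x_i$ to some finite dimensional subspace $\E'$. A one-form is a finite sum of terms $f_1\,df_2$. Derivatives are computed by the chain rule and the rule $\nabla\cdot x=D$. If $\nu=D-\dim\E'$ and $X$ is the Gram matrix of the $x_i-x_i'$, then
$$
\int F=\frac{\pi^{n\nu/2}}{\Gamma_n(\nu/2)}\int dx'\int_{X>0}F(x',X)\,(\det X)^{(\nu-n-1)/2}\,dX,
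$$
where $\Gamma_n$ is the multivariate Gamma function. For rapidly decreasing $F$, this extends to an entire function of $D$ which does not depend on $\E'$. As a distribution it has finite order, locally uniformly in $D$. Fubini's theorem, integration by parts, Euclidean invariance, linear substitutions and the Gaussian formula hold in their usual form. We need three further remarks.

(a) If $\int fF=0$ at $D=4$ for all $F$ on $\E$ of bounded support, then $f=0$. Indeed, if $f(x_0)\ne0$, take $F=\chi(|x-x_0|^2)/f$ for a bump function $\chi$ of small support.

(b) The measure is homogeneous of degree $D$ in each $x_i$, so the inversion $x\mapsto x/|x|^2$ has Jacobian $|x|^{-2D}$. Hence a M\"obius map $f$ with scale factor $\Omega$ has Jacobian $\Omega^D$. It also satisfies
\begin{equation}\label{mob}
|f(x)-f(y)|^2=\Omega(x)\Omega(y)|x-y|^2 .
\end{equation}

(c) Let $\Sp$ be the unit sphere of $\E\oplus\R$. The \emph{chart centered at} $y\in\Sp$ is stereographic projection from $-y$, normalized so that the metric is $\Omega^2dx^2$ with $\Omega=(1+|x|^2/4)^{-1}$. Then \eqref{mob} holds for the chordal distance. A function is \emph{supported in the chart} if its support is bounded in these coordinates. Given $n$, take a partition of unity by functions of the latitude, supported in bands so thin that any $n$ of them miss an open band. This writes an $n$-linear expression on $\Sp$ as a finite sum of terms, in each of which all arguments are supported in a single chart. We call this \emph{localization}. By (b), it defines a rotation invariant integral on $\Sp^n$.

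We write $[f]$ for the mean value of $f$ on $\Sp$. We fix a unit vector $b$ and set $u(x)=b\cdot x$. Then $\nabla^2u=-Du$ and $|\nabla u|^2=1-u^2$, so integration by parts gives
\begin{equation}\label{means}
[u^2]=\frac1{D+1},\qquad [\,|\nabla u|^2]=\frac D{D+1}.
\end{equation}

Let $\cV=\mathrm{Sym}^4\R^N$, with inner product $\langle g,g'\rangle=\sum g_{ijkl}g'_{ijkl}$, and write $g(\phi)=\sum g_{ijkl}\phi_i\phi_j\phi_k\phi_l$.

\begin{defn}
A {\bf source} on $\E$ or $\Sp$ is a quadruple $s=(g,z,a,m)$. Here $g$ is a function with values in $\cV$, $z$ and $m$ are functions with values in symmetric $N\times N$ matrices, and $a$ is a one-form with values in antisymmetric matrices. On $\E$ we require bounded support. The interaction of $s$ is
$$
V_s(\phi)=\int \frac1{4!}g(\phi)+\frac12\nabla\phi^Tz\nabla\phi+\nabla\phi^Ta\,\phi+\frac12\phi^Tm\phi .
$$
\end{defn}

Sources may depend meromorphically on $\ep$ near $0$. To make sums over graphs meaningful, we take them to be formal series without constant term in auxiliary variables, which may be nilpotent. An object is {\bf finite} if it has no pole at $\ep=0$, and a map is finite if it takes finite arguments to finite values. By polarization, a formal power series map is finite exactly when its multilinear terms are. Hence derivatives and compositions of finite maps are finite, and so is the inverse of a finite map with linear term the identity.

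On both $\E$ and $\Sp$, set
$$
P_\delta(x,y)=\frac{\Gamma(D/2-1-\delta)}{4^{1+\delta}\pi^{D/2}}\,|x-y|^{2-D+2\delta}.
$$
Then $P=P_0$ is the propagator of the conformally invariant free action $I_0$, which is $\frac12\int|\nabla\phi|^2$ in every chart. Consider a graph whose vertices carry differential operators such as those in $V_s$, and put $P_{\delta_e}$ on the edge $e$. If all $\mathrm{Re}\,\delta_e$ are large, the integrand has as many derivatives as we like, and its integral is defined. The \emph{amplitude} of the graph is the analytic continuation to $\delta_e=0$. Graphs with a self-loop have amplitude zero.

To carry out the continuation, let $\ell$ be a finite set of legs. Let $\mathcal P_\ell$ be the cone of positive semidefinite quadratic forms on $\{q\in\R^\ell:\sum q_i=0\}$. For momenta $q_i\in\E$ with sum zero, write $Q(q)=\sum Q_{ij}\,q_i\cdot q_j$.

\begin{defn}
A {\bf kernel} is a compactly supported distribution $T$ on the finite dimensional space of such quadratic forms, with support in $\mathcal P_\ell$.
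\end{defn}

A kernel is determined by its momentum space function $\langle T,e^{-Q(q)}\rangle$. Multiplying this function by $q_i\cdot q_j$ differentiates $T$, and kernels supported at $0$ correspond to polynomials. In position space, $T$ acts on a function $F$ on $\E^\ell$ by $F\mapsto\langle T,F^\sharp\rangle$, where
$$
F^\sharp(Q)=\int\bigl(e^{Q(\nabla)}F\bigr)(x,\dots,x)\,dx .
$$
We assume that $F$ has bounded support in the variable of one leg, and that $F$ and its derivatives grow polynomially. We eliminate the momentum of that leg from $Q$, so that $e^{Q(\nabla)}$ is a Gaussian average in the other variables. The derivatives of $F^\sharp$ are obtained by replacing $F$ with $\nabla_i\cdot\nabla_jF$, so $F^\sharp$ is smooth on the closed cone. It is holomorphic in $\ep$ if $F$ is. A tensor product of kernels acts in the same way, with one variable $x$ for each factor.

For $L>0$, write $P_\delta=P^L_\delta+R^L_\delta$, where
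$$
P^L_\delta=\int_0^L\alpha^\delta\,(4\pi\alpha)^{-D/2}e^{-|x-y|^2/4\alpha}\,d\alpha .
$$
The remainder $R^L_\delta$ is a smooth function of $|x-y|^2$ of polynomial growth. It is meromorphic in $(\ep,\delta)$ and regular at $(0,0)$.

\begin{lemma}\label{l:cont}
Amplitudes exist and are meromorphic in $\ep$. The amplitude of a connected graph on $\E$ with propagator $P_0^L$ is given by a meromorphic family of kernels supported in $|Q|\le\mathrm{const}\cdot L$.
\end{lemma}

\begin{proof}
We begin with the second claim. Give a leg to each external field and to each coefficient function at a vertex. In momentum space, Gaussian integration gives a finite sum of terms
$$
p_1(q)\int_{[0,L]^r}\prod_e\alpha_e^{\delta_e}\;p_2(\alpha)\,\Psi(\alpha)^{-D/2-k}\,e^{-Q_\alpha(q)}\,d\alpha ,
$$
with coefficients entire in $D$. Here $r$ is the number of edges, $p_1,p_2$ are polynomials, and $\Psi$ is the first Symanzik polynomial. Moreover $Q_\alpha\in\mathcal P_\ell$, $\Psi Q_\alpha$ is a polynomial in $\alpha$, and $|Q_\alpha|\le\mathrm{const}\cdot\max\alpha_e$.

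In the Hepp sector $\alpha_1\le\dots\le\alpha_r$, set $\alpha_j=Lt_j\cdots t_r$. Then $\Psi$ is $\prod t_j^{h_j}$ times a positive polynomial on $[0,1]^r$, where $h_j$ is the loop number of the first $j$ edges. Being bounded, $Q_\alpha$ is therefore smooth in $t$. So the sector contributes the push-forward, under $t\mapsto Q_\alpha$, of a smooth function times
$$
\prod_j t_j^{\,j-1+\delta_1+\dots+\delta_j-h_j(D/2+k)} .
$$
This distribution is meromorphic, with poles only where an exponent is a negative integer. At $\delta=0$, each exponent is either $j-1\ge0$ or a nonconstant function of $\ep$. Hence we may set $\delta=0$.

For the full propagator, sum over the sets of edges which carry $R^L_\delta$. Each term is a tensor product of the kernels just constructed, applied to a product of coefficient functions and remainders. On $\Sp$, localize and use \eqref{mob}, absorbing the powers of $\Omega$ into the vertices.
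\end{proof}

Let $\F(s;\phi)=-\log\bigl\langle e^{-V_s(\phi+\,\cdot\,)}\bigr\rangle$ be the usual sum over connected graphs with vertices from $V_s$, propagator $P$ and external field $\phi$. Let $W(s)=\F(s;0)$ be the sum over connected vacuum graphs.

Two kinds of transformations act on sources. First, let $f$ be a M\"obius map or a stereographic projection, with scale factor $\Omega$. Set $f^*\phi=\Omega^{D/2-1}\phi\circ f$, and define $f^*s$ by $V_{f^*s}(f^*\phi)=V_s(\phi)$. Explicitly,
\begin{equation}\label{pull}
f^*s=\bigl(\Omega^\ep\,g\circ f,\ z\circ f,\ f^*a,\ \Omega^2\,m\circ f+\cdots\bigr),
\end{equation}
where the omitted terms are finite and linear in $z$ and $dz$, and vanish for constant $\Omega$. Second, for a matrix valued function $\omega$ of bounded support, define $X_\omega s$ by
$$
V_{X_\omega s}(\phi)=\frac d{dt}\Big|_{t=0}(I_0+V_s)(e^{t\omega}\phi).
$$
This definition is compatible with $f^*$. If $z=a=0$, then
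\begin{equation}\label{gauge}
X_\omega s=\bigl(\omega\cdot g,\ \omega+\omega^T,\ \tfrac12d(\omega-\omega^T),\ \cdots\bigr),
\end{equation}
where $(\omega\cdot g)(\phi)=\frac d{dt}\big|_{t=0}\,g(e^{t\omega}\phi)$.

\begin{lemma}\label{l:sym}
(i) $\F(f^*s;f^*\phi)=\F(s;\phi)$ whenever $s$ and $f^*s$ are both sources.

(ii) On $\E$, with $j=-\omega^T\nabla^2\phi$, we have
$$
\partial_s\F(s;\phi)(X_\omega s)=\int j^T\phi-\partial_\phi\F(s;\phi)(P*j).
$$
On both $\E$ and $\Sp$, we have $dW_s(X_\omega s)=0$.

(iii) Let $s$ be a constant source on $\Sp$ with $a=0$. Then $dW_s(s')=dW_s([s'])$ for every source $s'$, where $[s']=([g'],[z'],0,[m'])$.

The statements about $W$ hold separately at each loop order.
\end{lemma}

\begin{proof}
(i) For large $\mathrm{Re}\,\delta_e$, change variables and use \eqref{mob}. This gives the identity with an extra factor $\Omega^{\delta_e}$ at each end of each edge. Now continue to $\delta_e=0$.

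(ii) This is the action principle \cite{bm}. The interaction $V_{X_\omega s}$ is the sum of $\int(\omega\phi)^T(-\nabla^2\phi)$ and $\partial_\phi V_s(\omega\phi)$. Suppose that $-\nabla^2$ acts on an edge $e$ joining the first of these vertices to another vertex. Set $\delta_e=0$ and keep the other $\delta_{e'}$ large. By the heat equation, $-\nabla^2P$ is the delta function, so $e$ is contracted. The contracted graphs cancel the graphs containing the vertex $\partial_\phi V_s(\omega\phi)$. Self-loops contribute zero. There remain the graphs in which $-\nabla^2$ acts on the external field, and these give the right hand side. For the last claim, set $\phi=0$; on $\Sp$, localize $\omega$ and $s$ and use (i).

(iii) For large $\mathrm{Re}\,\delta_e$, integrate first over all vertices except the vertex $x$ carrying $s'$. The result is a linear form in $s'(x)$ which is equivariant under the orthogonal group. It is therefore independent of $x$ on the scalar components, and zero on the one-form. Now integrate over $x$ and continue to $\delta_e=0$.

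Finally, a connected vacuum graph with $h$ loops has degree $h-1$ in $g$, and all these operations preserve the degree in $g$.
\end{proof}

\section{The Connes-Kreimer $\beta$-function for local couplings}

We now work on $\E$. Give $g,z,a,m$ the weights $0,0,1,2$, and give a derivative the weight $1$. A \emph{local expression} is a formal series of Euclidean covariant differential polynomials in $s$ with constant coefficients.

\begin{theorem}\label{t:bphz}
Minimal subtraction produces a map $Z=\mathrm{id}+\sum_{k\ge1}\ep^{-k}Z_k$ on sources and a functional $C=\sum_{k\ge1}\ep^{-k}C_k$ such that $\F(Zs;\phi)+C(s)$ is finite. Each component of $Z_k$ is a local expression, at least quadratic in $s$, of the weight of that component. Each $C_k$ is the integral of a local expression of weight $4$.
\end{theorem}

\begin{proof}
Define $\F^L$ as $\F$, but with the propagator $P_0^L$. Let $T^L_{n,r}$ be the kernel of the part of $\F^L(Zs;\phi)+C(s)$ of degree $n$ in $s$ and $r$ in $\phi$. It vanishes unless $r$ is even and $r\le 2n+2$. We choose the counterterms by increasing induction on $n$, and for each $n$ by decreasing induction on $r$, so that $T^L_{n,r}$ is finite for all $L$.

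Differentiation in $L$ sets $\alpha_e=L$ on one edge. Cutting this edge gives Polchinski's equation: $\partial_LT^L_{n,r}$ is obtained from $T^L_{n,r+2}$ by joining two legs, and from the products $T^L_{n',r'}\otimes T^L_{n-n',r+2-r'}$, $0<n'<n$, by joining one leg of each factor. Joining legs of momentum $\pm k$ multiplies by $e^{-Lk^2}$. In the first case we also integrate over $k$, which sends $e^{-Q}$ to
$$
\bigl(4\pi(L+Q_{kk})\bigr)^{-D/2}e^{-Q'} .
$$
Here $Q_{kk}\ge0$ is the coefficient of $k^2$, and $Q'$ is a smooth function of $Q$. Thus both operations are a multiplication by a finite smooth function followed by a push-forward. By induction, $\partial_LT^L_{n,r}$ is finite.

So the polar part of $T^L_{n,r}$, before its own counterterm is added, does not depend on $L$. By Lemma~\ref{l:cont}, it is supported at $Q=0$, and hence is a polynomial in the momenta. Write $a$ as a sum of terms $f_1\,df_2$, and consider the part of degree $k$ in $m$. Under $(q,L)\mapsto(tq,t^{-2}L)$, a graph with $h$ loops is multiplied by $t^{4-r-2k-h\ep}$. The rescaled polar part is therefore $t^{4-r-2k}$ times a polynomial in $\log t$. It is also a polynomial in $t$, so it is homogeneous of degree $4-r-2k$.

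The polar part thus vanishes for $r>4$. For $r=4,2$, integration by parts puts it in the form $V_{s'}$, where the components of $s'$ are local expressions of the stated weights. For $r=0$ it has the form stated for $C$. We subtract it. No pole occurs for $n=1$, since a self-loop only gives the continued integrals $\int_0^L\alpha^{-D/2}d\alpha$ and $\int_0^L\alpha^{-D/2-1}d\alpha$.

Finally, $\F(Zs;\phi)+C(s)$ is a sum over graphs with vertices $T^L_{n,r}$ and smooth edges $R^L_0$, with finitely many graphs in each degree. So it is finite.
\end{proof}

These are the usual minimally subtracted counterterms, i.e.~the negative part of the Connes-Kreimer factorization, with $L$ as the infrared regulator. By the weights, the $g$ and $z$ components of $Zs$ are pointwise functions of $(g,z)$. The $a$ component is linear in $a,dg,dz$, with coefficients depending on $(g,z)$. For $z=a=0$, write the first three components of the residue $Z_1$ as $Z_1^g(g)$, $Z_1^z(g)$ and $Z_1^a(g)(dg)$. The grading $Y$ by loop number acts on $Z_1^g$ as $g\partial_g-1$, and on $Z_1^z$ as $g\partial_g$.

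\begin{defn}\label{d:beta}
The anomalous dimension, the {\bf $\beta$-function} \cite{ck2}, and the Jack-Osborn functions $S$ and $B$ \cite{jo,fgs} are
$$
\gamma=-\tfrac12YZ_1^z,\qquad \beta=YZ_1^g+\gamma\cdot g,\qquad S=Z_1^a(g)(g),\qquad B=\beta-S\cdot g .
$$
The RGF in dimension $D$ is the flow of $\hB=-\ep g+B(g)$.
\end{defn}

The matrix $\gamma$ is symmetric and $S$ is antisymmetric, so $S\cdot g$ is tangent to the $O(N)$-orbit of $g$.

Call a source $s_0$ on $\E$ or $\Sp$ \emph{admissible} if $\F(s_0;\phi)-W(s_0)$ is finite for all finite $\phi$. By Lemma~\ref{l:sym}(i), this notion is conformally invariant.

\begin{lemma}\label{l:adm}
A source $s_0$ on $\E$ is admissible if and only if $Z^{-1}s_0$ is finite.
\end{lemma}

\begin{proof}
One direction is Theorem~\ref{t:bphz}. Suppose that $s_0$ is admissible and that $s=Z^{-1}s_0$ has a pole. Take a coefficient of $s$ with a pole, of lowest degree in the auxiliary variables, and let $s'$ be its leading Laurent coefficient. The multilinear terms of $\F(Zs;\phi)-W(Zs)$ are finite maps, and the linear term is $V_s(\phi)$. Hence $V_{s'}=0$ at $D=4$.

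By polarization and (a) of \S2, $g'=0$, and the differential operator defined by $(z',a',m')$ kills every $\phi$. Apply this operator at a point $x_0$ to $(e\cdot(x-x_0))^k$, for $e\in\E$ and $k=2,1,0$. We get in turn $z'=0$, $a'=0$ and $m'=0$, a contradiction.
\end{proof}

Let $W_h$ be the part of $W$ with $h$ loops, and set
$$
\tW=\ep\,YW=\ep\sum_h h\,W_h .
$$
The next result is the analogue for vacuum graphs of the holomorphy of the beta character \cite[\S6]{br}. No vacuum counterterm is needed.

\begin{proposition}\label{p:vac}
$\tW\circ Z$ is finite.
\end{proposition}

\begin{proof}
Let $\theta_t$ replace a component $f(x)$ of weight $w$ by $t^wf(tx)$. It does not depend on $\ep$, and it commutes with $Z$. Lemma~\ref{l:sym}(i) for a dilation gives $t^{-\ep}W_h(\theta_ts)=t^{-h\ep}W_h(s)$. Since $C$ has weight $4$, we have $t^{-\ep}C(\theta_ts)=C(s)$. Therefore
$$
\tW(Zs)=-\frac d{dt}\Big|_{t=1}t^{-\ep}\,(W\circ Z+C)(\theta_ts),
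$$
which is finite by Theorem~\ref{t:bphz}.
\end{proof}

\section{The beta character of the sphere}

Minimal subtraction in a fixed chart breaks the rotational symmetry of $\Sp$. We restore the symmetry by measuring the renormalized source at each point in the chart centered at that point. Let $Z_y$ be the map $Z$, transported to $\Sp-\{-y\}$ by \eqref{pull} and the chart centered at $y$.

\begin{defn}
For a source $s_0$ on $\Sp$, set
$$
(\cR s_0)(y)=(Z_y^{-1}s_0)(y).
$$
Let $Z_\Sp=\cR^{-1}$. The {\bf beta character of the sphere} is $\cA=\tW\circ Z_\Sp$.
\end{defn}

At the center of a chart, $\Omega=1$, $d\Omega=0$, and the Christoffel symbols vanish. The first three components of $Z^{-1}$ contain at most one derivative, so the first three components of $\cR$ are given by the same formulas as those of $Z^{-1}$. The $m$ component is given by the flat formula with covariant derivatives, plus a function of $(g,z)$ coming from $\nabla^2\Omega$. Hence $\cR$ is a series of rotation covariant differential polynomials with constant coefficients, and its linear term is the identity. The same is then true of $Z_\Sp$, and the first three components of $Z_\Sp$ are those of $Z$.

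Let $K$ be the generator of the action \eqref{pull} of the conformal vector field $\xi=\nabla u$ on $\Sp$. The infinitesimal scale factor of $\xi$ is $-u$, so
\begin{equation}\label{K}
Ks=\mathcal L_\xi s-u\,(\ep g,\,0,\,0,\,2m)+(0,0,0,\cdots),
\end{equation}
where $\mathcal L_\xi$ is the Lie derivative and the omitted terms vanish for $z=0$. For a vector field $X$ on the space of sources, let $X^\flat$ be its expression in renormalized sources:
$$
X^\flat(s)=(dZ_\Sp)_s^{-1}X(Z_\Sp s).
$$

\begin{proposition}\label{p:sphere}
$\cA$ and $K^\flat$ are finite, and $X_\omega^\flat$ is finite for finite $\omega$. Moreover, $d\cA(K^\flat)=d\cA(X_\omega^\flat)=0$.
\end{proposition}

\begin{proof}
We first claim that a source $s_0$ supported in a chart is admissible if and only if $\cR s_0$ is finite. Let $y$ be the center of the chart, and let $s$ be a finite source supported in it. The value of $\cR Z_ys$ at $x$ is $(Z_x^{-1}Z_ys)(x)$. This depends only on the germ of $s$ at $x$, so in computing it we may assume that $s$ is also supported in the chart centered at $x$. By Lemma~\ref{l:adm} in the first chart, $Z_ys$ is admissible. By the same lemma in the second chart, $Z_x^{-1}Z_ys$ is finite. Thus $\cR Z_y$ is a finite map, and so is its inverse. Hence $\cR s_0$ is finite if and only if $Z_y^{-1}s_0$ is, and the claim follows.

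By localization, it suffices to show that $\cA(s)$ is finite when $s$ is finite and supported in one chart. Then
$$
\cA(s)=(\tW\circ Z_y)\bigl((\cR Z_y)^{-1}s\bigr),
$$
which is finite by Lemma~\ref{l:sym}(i) and Proposition~\ref{p:vac}.

The vector fields are local, so we may assume that $s$ and $\omega$ are supported in one chart. If $s$ is finite, then $s_0=Z_\Sp s$ is admissible. Let $\tau^2=0$. By Lemma~\ref{l:sym}(i),(ii), $s_0+\tau Ks_0$ and $s_0+\tau X_\omega s_0$ are admissible. Their images under $\cR$ are $s+\tau K^\flat(s)$ and $s+\tau X^\flat_\omega(s)$, which are therefore finite.

The last statement holds because $K$ and $X_\omega$ annihilate each $W_h$.
\end{proof}

\section{The conformal Ward identity}

The $\beta$-function now appears in the action of the conformal group on renormalized sources. We combine $K$ with a change of fields which cancels the anomalous dimension. Set
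$$
\tK(s)=K^\flat(s)+X^\flat_\omega(s),\qquad \omega=u\,\bigl(\gamma(g)-S(g)\bigr).
$$
By Proposition~\ref{p:sphere}, $\tK$ is finite and
\begin{equation}\label{ward}
d\cA_s\bigl(\tK(s)\bigr)=0 .
\end{equation}
Since $\omega$ is at least quadratic in $g$, the linear term of $\tK$ is $K$.

\begin{lemma}\label{l:K}
Let $z=a=0$. Then the $g$ component of $\tK(s)$ is
$$
\nabla u\cdot\nabla g+u\,\hB(g).
$$
The $z$ component vanishes, and the $a$ component vanishes if $g$ is constant.
\end{lemma}

\begin{proof}
The first three components of $Z_\Sp$, $K$ and $X_\omega$ do not involve $m$, so we drop $m$ throughout. Then $Z_\Sp=\mathrm{id}+\sum\ep^{-k}Z_k$, and the $Z_k$ do not involve $D$ or the metric. In particular, $Z_\Sp$ commutes with the flow of $\xi$, and $\mathcal L_\xi^\flat=\mathcal L_\xi$.

Take $s$ and $\omega$ independent of $\ep$. The difference $X_\omega^\flat-X_\omega$ contains only negative powers of $\ep$. It is finite, so it vanishes.

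Let $\mathcal Ns=(g,0,0)$, so that $K=\mathcal L_\xi-\ep u\mathcal N$. Expanding in powers of $\ep$, we get
$$
(\ep u\mathcal N)^\flat(s)=\ep u\mathcal Ns+u\mathcal NZ_1(s)-(dZ_1)_s(u\mathcal Ns)+O(\ep^{-1}).
$$
The negative powers again vanish by finiteness. For $z=a=0$, Definition~\ref{d:beta} gives
$$
K^\flat(s)=\bigl(\nabla u\cdot\nabla g+u(-\ep g+YZ_1^g),\ -2u\gamma,\ S\,du+\cdots\bigr),
$$
where the omitted terms are linear in $dg$. By \eqref{gauge},
$$
X_\omega s=\bigl(u(\gamma-S)\cdot g,\ 2u\gamma,\ -d(uS)\bigr).
$$
Adding these proves the lemma.
\end{proof}

Let $\cC=\cV\oplus\mathrm{Sym}^2\R^N$ be the space of constant sources $c=(g,m)$ with $z=a=0$. Let $\cA_0$ be the restriction of $\cA$ to $\cC$, and let $J=\partial\hB/\partial g$ be the Jacobian matrix of the RGF. For $h,h'\in\cC$, set
$$
H_c(h,h')=-(D+1)\,d^2\cA_c(uh,uh').
$$
This is a finite symmetric bilinear form on $\cC$, whose coefficients are power series in $c$.

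\begin{proposition}\label{p:hess}
There are finite power series $\kappa(c)\in\cC$ and $M(c)\in\mathrm{End}(\cC)$ of the form
$$
\kappa=\begin{pmatrix}\hB(g)\\ -2m+O(c^2)\end{pmatrix},\qquad
M=\begin{pmatrix}D+J(g)&0\\ O(c)&D-2+O(c)\end{pmatrix},
$$
such that $d\cA_0(Mh)=H(h,\kappa)$ for all $h\in\cC$.
\end{proposition}

\begin{proof}
The $m$ component of $\tK(c)$ is a covariant differential expression which is linear in $u$, so it is a multiple of $u$. By Lemma~\ref{l:K} and \eqref{K}, $\tK(c)=u\kappa(c)$ with $\kappa$ as stated. Differentiating \eqref{ward} at $c$ in the direction $uh$ gives
\begin{equation}\label{ward2}
d^2\cA_c(uh,u\kappa)+d\cA_c\bigl(d\tK_c(uh)\bigr)=0 .
\end{equation}

We claim that $d\cA_c(s')=d\cA_c([s'])$ for all $s'$. The scalar components of $(dZ_\Sp)_c(s')$ are constant linear combinations of the scalar components of $s'$, their Laplacians, and the divergence of $a'$. Laplacians and divergences have mean zero, so $(dZ_\Sp)_c$ commutes with $[\,\cdot\,]$. The source $Z_\Sp c$ is constant with $a=0$. The claim now follows from Lemma~\ref{l:sym}(iii).

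Define $Mh=(D+1)[d\tK_c(uh)]$. This is finite, and it lies in $\cC$ by Lemma~\ref{l:K}. Then \eqref{ward2} is the required identity. For $h=(h_g,h_m)$, the $g$ component of $d\tK_c(uh)$ is $|\nabla u|^2h_g+u^2Jh_g$, and the $m$ component is $(|\nabla u|^2-2u^2)h_m+O(c)$. The form of $M$ follows from \eqref{means}.
\end{proof}

\begin{lemma}\label{l:pos}
At $c=0$ and $\ep=0$, we have $H(h,h)=\dfrac{\langle h,h\rangle}{36(16\pi^2)^2}$ for $h\in\cV$.
\end{lemma}

\begin{proof}
$W$ has no linear term, so $\cA$ and $\tW$ have the same quadratic term. For $z=a=m=0$ it comes from the three loop graph with two vertices, and equals
$$
-\frac{3\ep}{2\cdot4!}\iint\langle g(x),g(y)\rangle\,P(x,y)^4 .
$$
By rotation invariance and a beta integral,
$$
\int_\Sp|x-y|^{-2p}u(y)\,dy=2^{D-2p}\pi^{D/2}\,\frac{p\,\Gamma(D/2-p)}{\Gamma(D-p+1)}\;u(x).
$$
For $p=2D-4$, the coefficient of $u(x)$ is $\pi^2/(12\ep)+O(1)$. At $D=4$ we have $P=(4\pi^2)^{-1}|x-y|^{-2}$ and $(D+1)\int u^2=\mathrm{vol}(S^4)=8\pi^2/3$. Thus
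$$
H(h,h)=\frac3{4!}\cdot\frac1{(4\pi^2)^4}\cdot\frac{\pi^2}{12}\cdot\frac{8\pi^2}3\,\langle h,h\rangle
=\frac{\langle h,h\rangle}{36(16\pi^2)^2}.\qedhere
$$
\end{proof}

\section{The main theorem}

Proposition~\ref{p:hess} is a gradient formula for the vector field $M\kappa$, whose $g$ component is $(D+J)\hB$. The following lemma removes the factor $D+J$ without changing the potential. Let $g^I$ be orthonormal coordinates on $\cV$, let $\cO=\R[[\ep,g]]$, and let $\mathfrak m$ be the maximal ideal of $\cO$. Repeated indices are summed.

\begin{lemma}\label{l:alg}
Suppose that $A\in\cO$ satisfies $\partial A=G'(D+J)\hB$ for a symmetric matrix $G'$ over $\cO$. Then $\partial A=G\hB$ for a symmetric matrix $G$ over $\cO$ with $G\equiv4G'\pmod{\mathfrak m}$.
\end{lemma}

\begin{proof}
Set $T=G'(D+J)$ and $\Lambda=DJ+J^2$. Differentiating $\partial_IA=T_{IL}\hB^L$ gives
$$
\partial_K\partial_IA=(G'\Lambda)_{IK}+(\partial_K T_{IL})\hB^L .
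$$
The left hand side is symmetric. Hence $G'\Lambda-\Lambda^TG'=U_L\hB^L$, where
$$
(U_L)_{IK}=\partial_IT_{KL}-\partial_KT_{IL}.
$$
For $k\ge1$, it follows that
$$
G'\Lambda^k-(\Lambda^T)^kG'=\Bigl(\sum_{i+j=k-1}(\Lambda^T)^i\,U_L\,\Lambda^j\Bigr)\hB^L ,
$$
and the matrix in parentheses is antisymmetric.

The entries of $J$ lie in $\mathfrak m$. So $J=\psi(\Lambda)$, where
$$
\psi(t)=\tfrac12\bigl(\sqrt{D^2+4t}-D\bigr)\in t\,\R[[\ep,t]].
$$
Summing the previous identities with the coefficients of $\psi$, which converges $\mathfrak m$-adically, we obtain
$$
\tfrac12(T-T^T)_{IK}=\tfrac12(G'J-J^TG')_{IK}=E_{IKL}\hB^L,\qquad E_{IKL}=-E_{KIL}.
$$
Now define the symmetric matrix
$$
G_{IK}=\tfrac12(T+T^T)_{IK}+(E_{ILK}+E_{KLI})\hB^L .
$$
Since $E_{KLI}\hB^K\hB^L=0$, we get
$$
G_{IK}\hB^K=\tfrac12(T+T^T)_{IK}\hB^K+E_{IKL}\hB^L\hB^K=T_{IK}\hB^K=\partial_IA .
$$
Modulo $\mathfrak m$, we have $G\equiv T\equiv4G'$.
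\end{proof}

Call a tensor valued series in $g$ \emph{universal} if it is a sum of contractions of copies of $g$ along graphs, with coefficients in $\R[[\ep]]$ independent of $N$. Such a series is $O(N)$-equivariant.

\begin{theorem}\label{t:main}
For the theory of $N$ scalar fields with general quartic interaction in dimension $4-\ep$, there are a universal series $A\in\cO$ and a universal symmetric matrix $G$ over $\cO$ such that
$$
\frac{\partial A}{\partial g^I}=G_{IK}\,\bigl(-\ep g+B(g)\bigr)^K,\qquad
G_{IK}\equiv\frac{\delta_{IK}}{144(16\pi^2)^2}\pmod{\mathfrak m}.
$$
The potential is $A(g)=\cA_0(g,m_*(g))$ for a universal series $m_*(g)=O(g^2)$. In particular, setting $\ep=0$, the four dimensional flow is a gradient flow to all orders.
\end{theorem}

\begin{proof}
We expand all finite quantities in powers of $\ep$; the coefficients are real. At $c=0$ and $\ep=0$, the matrix $M$ is $\mathrm{diag}(4,2)$, so $M$ is invertible over $\R[[\ep,c]]$. Set
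$$
v=M\kappa,\qquad \mathcal G(h,h')=H(M^{-1}h,M^{-1}h').
$$
Then $\mathcal G$ is symmetric, and Proposition~\ref{p:hess} reads
\begin{equation}\label{biggrad}
d\cA_0(h)=\mathcal G(h,v).
\end{equation}
The components of $v$ are
$$
v_g=(D+J)\hB=-\ep(D-\ep)g+O(g^2),\qquad v_m=-2(D-2)m+O(c^2).
$$

We look for a series $m_*(g)=\sum_{n\ge2}m_n(g)$, with $m_n$ homogeneous of degree $n$, whose graph is invariant under $v$:
$$
dm_*(v_g)=v_m(g,m_*(g)).
$$
In degree $n$, this equation expresses $\bigl(2(D-2)-n\ep(D-\ep)\bigr)m_n$ in terms of the $m_k$ with $k<n$. The factor in front of $m_n$ is a unit of $\R[[\ep]]$, so there is a unique solution.

Let $\iota(g)=(g,m_*(g))$, $A=\cA_0\circ\iota$ and $G'=\iota^*\mathcal G$. Since $v\circ\iota=d\iota(v_g)$, equation \eqref{biggrad} pulls back to
$$
\partial A=G'(D+J)\hB .
$$
Lemma~\ref{l:alg} now gives $G$. Modulo $\mathfrak m$, we have $G\equiv4G'\equiv\frac14H|_\cV$, which is computed in Lemma~\ref{l:pos}.

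The series $Z$ and $W$ are sums over connected graphs with coefficients independent of $N$. Every later step only composes, differentiates or transposes such sums, or inverts a series whose leading term is scalar on each component. So $m_*$, $A$ and $G$ are universal.
\end{proof}

\begin{remark}
Equation \eqref{main} is covariant under formal changes of the coupling. It therefore holds in every renormalization scheme related to minimal subtraction by a finite change of $g$.
\end{remark}

One motivation in \cite{wz1,wz2} was to exclude complex critical exponents. The one loop approximation cannot decide this when its eigenvalues are degenerate. Let $\mathbb K$ be the field of real Puiseux series in $\ep$, ordered by $\ep>0$.

\begin{corollary}\label{c:real}
Let $g_*\in\cV\otimes\mathbb K$ have positive order in $\ep$, and suppose that $-\ep g_*+\beta(g_*)$ is zero or is tangent to the $O(N)$-orbit of $g_*$. Then $\hB(g_*)=0$, and the stability matrix $J(g_*)$ is diagonalizable over $\mathbb K$. In particular, its eigenvalues are real to all orders in $\ep$.
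\end{corollary}

\begin{proof}
The matrix $G(g_*)$ is positive definite over $\mathbb K$. The vector $\hB(g_*)$ is tangent to the orbit and $A$ is $O(N)$-invariant, so $G(\hB,\hB)=dA(\hB)=0$ at $g_*$. Hence $\hB(g_*)=0$; this step is the argument of \cite{fgs}. Differentiating \eqref{main} now shows that $GJ$ is the Hessian of $A$ at $g_*$. So $J(g_*)$ is self-adjoint for $G(g_*)$, and the spectral theorem holds over the real closed field $\mathbb K$.
\end{proof}

In \cite{br}, the regularization parameter is the spectral parameter of the Lax pair. It has a similar role here. Since $B$ does not depend on $\ep$, expanding \eqref{main} gives a symmetric analogue of a Lenard chain.

\begin{corollary}
Write $A=\sum\ep^kA_k$ and $G=\sum\ep^kG_k$. Then $\partial A_0=G_0B$, and $\partial A_k=G_kB-G_{k-1}\,g$ for all $k\ge1$.
\end{corollary}

\section{Worked examples}

We conclude with two computations in which Theorem~\ref{t:main} can be compared with known results.

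The first tests the constant in Lemma~\ref{l:pos}. Set $\bar g=g/16\pi^2$. At one loop,
$$
\frac{\hB_{ijkl}}{16\pi^2}=-\ep\bar g_{ijkl}+\bar g_{ijmn}\bar g_{mnkl}+\bar g_{ikmn}\bar g_{mnjl}+\bar g_{ilmn}\bar g_{mnjk}+O(g^3).
$$
The theorem then forces
$$
A\equiv\frac1{144}\Bigl(-\frac\ep2\,\bar g_{ijkl}\bar g_{ijkl}+\bar g_{ijkl}\bar g_{klmn}\bar g_{mnij}\Bigr)\pmod{\mathfrak m^4}.
$$
At the Wilson-Fisher fixed point with $O(N)$ symmetry,
$$
\bar g_{ijkl}=\frac\ep{N+8}(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+O(\ep^2),
$$
and we find
$$
\frac\pi2A=-\frac\pi{576}\,\frac{N(N+2)}{(N+8)^2}\,\ep^3+O(\ep^4).
$$
This is the leading correction to the normalized sphere free energy $\widetilde F$ obtained in \cite{gk}. That computation uses the sphere integral with three vertices, whereas ours uses only the graph with two vertices and the gradient formula.

The second concerns primitive diagrams. Let $\Gamma$ be a connected $4$-regular graph with at least five vertices, in which every edge cut with at most four edges consists of the four edges at one vertex. For each vertex $w$, the four point graph $\Gamma-w$ is primitive in the Connes-Kreimer Hopf algebra. Set $\ep=0$ in \eqref{main}, and contract the free index with a tensor placed at $w$. Distinct graphs give linearly independent contractions for large $N$, so we may compare the coefficients of $(\Gamma,w)$.

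A nonconstant term of $G$ produces only graphs with a cut of at most four edges and at least two vertices on each side. The terms $\gamma\cdot g$ and $S\cdot g$ produce only graphs with a cut of two edges. Neither kind contributes to $\Gamma$. Hence, once symmetry factors are removed, the residue of $\Gamma-w$ is a fixed multiple of the coefficient of $\Gamma$ in $A$. In particular it does not depend on $w$. This is the invariance of Feynman periods under completion \cite{sch}, and Theorem~\ref{t:main} extends it to all diagrams with subdivergences.

The argument of \S\S5-6 uses only the finite action of the conformal group on renormalized sources, and the nonvanishing of the leading two point function. We expect it to apply to Yukawa and gauge theories as well, but the constructions of \S\S2-4 remain to be carried out for them.

\end{document}
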